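# A polycyclic metabelian group that is not Hilbert–Schmidt stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levit and Vigdorovich reduced the Hilbert–Schmidt stability of all finitely generated metabelian groups, and of all virtually polycyclic groups, to statements about density of periodic measures. We show that these statements are false. There is an action of $\mathbb Z^{10}$ by automorphisms of $\mathbb T^{22}$ whose periodic measures are not dense, and a group $\mathbb Z^{10}\ltimes\mathbb Z^{22}$ that is not Hilbert–Schmidt stable. The proof rests on a uniform non-concentration theorem for invariant measures, with no entropy hypothesis. We deduce that theorem from a version of the quantitative Subspace Theorem whose bound is polynomial in the dimension.

## 1. Introduction

A countable group $G$ is *Hilbert–Schmidt (HS) stable* if every sequence of maps $G\to \mathrm U(n_i)$ that is pointwise asymptotically multiplicative in the normalized Hilbert–Schmidt norm is pointwise asymptotic to a sequence of homomorphisms $G\to\mathrm U(n_i)$. A *trace* on $G$ is a normalized positive definite class function. Hadwin and Shulman [HS, Theorem 4] proved that an amenable group is HS-stable if and only if every trace is a pointwise limit of normalized traces of finite-dimensional unitary representations.

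An action on a compact space has *dense periodic measures* if its finitely supported invariant probability measures are weak-∗ dense among all invariant probability measures.

### Previous results

Levit and Vigdorovich [LV] proved that the following statements are equivalent:

1. All groups $\mathbb Z^d\ltimes\mathbb Z^k$ are HS-stable.
2. All virtually polycyclic groups are HS-stable.
3. Every abelian subgroup of every $\mathrm{GL}_k(\mathbb Z)$ acts on $\mathbb T^k$ with dense periodic measures.
4. The same holds for every amenable subgroup.

They left these statements undecided. They also asked whether all finitely generated metabelian groups are HS-stable [LV, Question 5]. They showed that this is equivalent to density of periodic measures for all algebraic $\mathbb Z^d$-actions with the descending chain condition.

On the positive side, finitely generated virtually nilpotent groups are HS-stable ([LV]; independently [ES] in the nilpotent case). Yaari [Y] settled the case $d=1$: every finitely generated group $\mathbb Z\ltimes A$ with $A$ abelian is HS-stable.

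On the negative side, Eckhardt [Ec] constructed finitely presented residually finite solvable groups that are not HS-stable. His finitely generated examples are neither metabelian nor polycyclic. To my knowledge, both problems of [LV] have remained open.

### New results

**Theorem 1.** *There is an action of $\mathbb Z^{10}$ by automorphisms of $\mathbb T^{22}$ without dense periodic measures, and the dual semidirect product $\mathbb Z^{10}\ltimes \mathbb Z^{22}$ is not HS-stable. Thus statements 1–4 are false, and [LV, Question 5] has a negative answer.*

Polycyclic groups are stable in permutations [BLT, Corollary 8.2]. Hence **permutation stability does not imply HS-stability**. The failure of the opposite implication was shown in [ES].

To state the general result, let $K$ be a number field of degree $D$ with ring of integers $\mathcal O$. The letter $\sigma$ ranges over the $D$ embeddings $K\to\mathbb C$, extended $\mathbb R$-linearly to $K_{\mathbb R}=K\otimes\mathbb R$. Let $U\le\mathcal O^\times$, and let $\mathfrak m\subset K$ be a $U$-invariant subgroup isomorphic to $\mathbb Z^D$. Then $U$ acts on the torus $X=K_{\mathbb R}/\mathfrak m$. Write $\pi:K_{\mathbb R}\to X$ for the projection.

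Call $\sigma$ *central* if $|\sigma u|=1$ for all $u\in U$. If $U$ is infinite, some embedding is non-central, by Kronecker's theorem.

**Theorem 2.** *If $U$ has rank at least $10$ and some embedding is central, then $(U,X)$ does not have dense periodic measures, and $U\ltimes\mathfrak m$ is not HS-stable.*

Put
$$V_0=\{v\in K_{\mathbb R}:\sigma v=0\text{ for all non-central }\sigma\},$$
$$\Omega(b,\varepsilon)=\{v\in K_{\mathbb R}: |\sigma v|<b\text{ for central }\sigma,\ \ |\sigma v|<\varepsilon\text{ for non-central }\sigma\}.$$
The next two results do not require a central embedding.

**Theorem 3.** *If $U$ has rank at least $10$, then for every $b>0$,*
$$\lim_{\varepsilon\to0}\ \sup_\mu\ \mu\big(\pi(\Omega(b,\varepsilon))\setminus\pi(V_0)\big)=0,$$
*where $\mu$ ranges over all $U$-invariant Borel probability measures on $X$.*

**Corollary 4.** *Let $U$ have rank at least $10$. Every weak-∗ limit of uniform measures on finite $U$-orbits of size tending to infinity gives mass zero to each coset of $\pi(V_0)$. In particular, it has no atoms.*

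Our method does not decide ranks $2$ to $9$. In particular, it does not decide the rank two examples in [LV, Questions 3 and 4].

### Method

Suppose that an invariant measure gives mass $\delta$ to points that are exponentially close, at scale $e^{-L}$, to a bounded part of $\pi(V_0)$. In rank $d$, averaging produces an exceptional Diophantine configuration of about $n=\delta^{-1/(d-1)}$ points. We show that such configurations exist for only $O(n^8\log n)$ dyadic values of $L$. For $d\geq10$, the masses are therefore summable over dyadic scales.

A polynomial bound in $n$ is essential here. The interval theorem of Evertse and Ferretti [EF, Theorem 2.3] holds in a more general setting than we need, but its bound contains a factor $2^{2N}$ in dimension $N$. Section 2 proves a polynomial substitute.

That proof follows the Roth–Schmidt method [S], with an auxiliary polynomial in the style of Faltings–Wüstholz [FW] and [EF]. That such a polynomial can accommodate different weights at different scales was noted by Evertse and developed by Stephan [St]. The new step is to impose vanishing along determinantal hypersurfaces in $N^2$ variables, instead of passing to an exterior power of exponentially large dimension.

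## 2. An interval theorem with a polynomial bound

Fix a number field $E\subset\mathbb R$ of degree $f$ and a constant $c_0\ge1$. In this section, implied constants depend only on $E$ and $c_0$.

Call $\Lambda\in\mathrm{GL}_N(E)$ *admissible* if its entries are algebraic integers all of whose conjugates have modulus at most $c_0$. Its determinant is a nonzero algebraic integer with conjugates bounded by $N!c_0^N$. Consequently
$$\big|\log|\det\Lambda|\big|=O(N^2),\qquad |(\Lambda^{-1})_{ij}|\le e^{O(N^2)}.\tag{1}$$

Given $A_1,\dots,A_N>0$, let $\lambda_1\le\dots\le\lambda_N$ be the successive minima of $\mathbb Z^N$ for the norm
$$\|x\|=\max_i |(\Lambda x)_i|/A_i .$$
Minkowski's second theorem gives
$$|\det\Lambda|/N!\ \le\ \prod_i A_i\lambda_i\ \le\ |\det\Lambda|.\tag{2}$$
If $\lambda_k<\lambda_{k+1}$, let $T_k\subset\mathbb Q^N$ be the span of the integer vectors of norm less than $\lambda_{k+1}$. It has dimension $k$.

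For a reduced fraction put $\operatorname{ht}(p/q)=\log\max(|p|,|q|)$. For a subspace $T\subset\mathbb Q^N$, let $\operatorname{ht}(T)$ be the largest height of an entry of its reduced row echelon basis.

**Theorem 5.** *Let $N\ge2$ and $0<\beta,\gamma\le1$. Call $R\ge1$ bad if there are an admissible $\Lambda$, numbers $A_i\in[e^{-R},e^R]$ and an index $1\le k<N$ such that*
$$\lambda_{k+1}\ge e^{\gamma R}\lambda_k\qquad\text{and}\qquad\operatorname{ht}(T_k)\ge\beta R.$$
*The number of intervals $[2^j,2^{j+1})$, $j\geq0$, containing a bad number is*
$$O\big(N^4\gamma^{-2}\log(N/\gamma)+\log(1/\beta)\big).$$

The data $\Lambda$, $A_i$ and $k$ may depend on $R$.

### Two lemmas

Consider polynomials in $m$ blocks of variables, and fix positive integers $r_1,\dots,r_m$. For a multi-index $\alpha=(\alpha_1,\dots,\alpha_m)$ put
$$\operatorname{ord}\alpha=\sum_h|\alpha_h|/r_h,\qquad \partial_\alpha=\partial^\alpha/\alpha!.$$
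The *index* of $P$ at a point is the least value of $\operatorname{ord}\alpha$ for which $\partial_\alpha P$ does not vanish there. It is additive on products and invariant under invertible linear substitutions within each block. The set of points of index at least $1$ is Zariski closed. We write $\|P\|_1$ for the sum of the moduli of the coefficients of $P$.

We use Evertse's sharpening of Roth's lemma [Ev, Theorem 3]. The following is its case of index bound $1$, with the explicit constants weakened.

**Lemma 6 (Evertse).** *There is an absolute constant $\kappa\ge1$ with the following property. Let $m\ge2$, let $0\ne P\in\mathbb Z[z_1,\dots,z_m]$ have degree at most $r_h$ in $z_h$, and let $c_1,\dots,c_m\in\mathbb Q$. Suppose that $r_h/r_{h+1}\ge m^\kappa$ for $h<m$, and that*
$$r_h\operatorname{ht}(c_h)\ge m^{\kappa m}\big(r_1+\dots+r_m+\log\|P\|_1\big)\quad\text{for all }h.$$
*Then $P$ has index less than $1$ at $(c_1,\dots,c_m)$.*

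The second lemma is a form of Davenport's lemma (compare [S]).

**Lemma 7.** *Suppose $\lambda_k<\lambda_{k+1}$. After permuting the rows of $\Lambda$ together with the $A_i$, there is a nonsingular integer matrix $G$ whose first $k$ columns span $T_k$, and such that, with $B=\operatorname{diag}(A_i\lambda_i)$, the matrix $C=B^{-1}\Lambda G$ satisfies*
$$|C_{ij}|\le N2^N\ \text{ for all }i,j,\qquad |C_{ij}|\le N2^N\lambda_k/\lambda_{k+1}\ \text{ for }j\le k<i.$$

*Proof.* Let the columns of $G_0$ be independent integer vectors of norms $\lambda_1,\dots,\lambda_N$. Put $A=\operatorname{diag}(A_i)$ and $J=\operatorname{diag}(\lambda_i)$. The entries of $A^{-1}\Lambda G_0J^{-1}$ have modulus at most $1$.

Gaussian elimination with partial pivoting writes this matrix, after a row permutation, as $M_-M_+$. Here $M_-$ is lower unitriangular with entries bounded by $1$, and $M_+$ is invertible and upper triangular with entries bounded by $2^N$. Thus
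$$B^{-1}\Lambda G_0=(J^{-1}M_-J)(J^{-1}M_+J).$$
The $(i,l)$ entry of the first factor is bounded by $\lambda_l/\lambda_i$ for $l\le i$.

The second factor is upper triangular with the same diagonal as $M_+$. From its $j$th column subtract integer multiples of columns $j-1,\dots,1$, in that order, so that each entry is bounded in modulus by the diagonal entry in its row. Applying the same column operations to $G_0$ gives $G$. Then
$$|C_{ij}|\le2^N\sum_{l\le\min(i,j)}\lambda_l/\lambda_i,$$
which gives both bounds. ∎

### Proof of Theorem 5

**Step 0: parameters.** Let $C_*$ be a sufficiently large constant depending on $E$ and $c_0$. The implied constants below do not depend on $C_*$. Put
$$m=\lceil C_*N^4\gamma^{-2}\rceil,\qquad\theta=\frac{m}{8N^3}\ge2.$$
We show that there are no bad numbers $R_1,\dots,R_m$ with
$$R_1\ge\beta^{-1}m^{\kappa m+1},\qquad R_{h+1}\ge2m^\kappa R_h.\tag{3}$$
By greedy selection, the bad numbers then meet $O(m\log m+\log(1/\beta))$ dyadic intervals, which proves the theorem.

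Suppose that (3) holds. Apply Lemma 7 at each $R_h$, obtaining $\Lambda_h,k_h,G_h,B_h,C_h$. By (1), the minima at scale $R_h$ satisfy $|\log\lambda_i|\le R_h+O(N^2)$. Since $R_h\ge m$, this and (2) give
$$|\log (B_h)_{ii}|\le3R_h,\qquad\log\det B_h\le O(N^2).\tag{4}$$

Let $S$ be sufficiently large in terms of all these data, and set
$$r_h=\lceil S/R_h\rceil,\qquad r=\sum_hr_h\le 3S/R_1,\qquad t=7\sqrt{fm}\,S/N.$$
Let $\mathcal P$ be the space of polynomials in $m$ matrices of variables $Y_1,\dots,Y_m$, each of size $N\times N$, that are homogeneous of degree $r_h$ in $Y_h$. Its dimension is at most $N^{2r}$. Put $M=N^2$.

Let $\Delta_h$ be the determinant of the lower right corner of $Y_h$ of size $\ell_h=N-k_h$. Define the complex variety
$$\mathcal D=\{(Y_1,\dots,Y_m):\Delta_h(Y_h)=0\text{ for all }h\}.$$
Matrix products such as $BY$ are taken block by block.

**Step 1: few monomials have large weight.** Give each variable in row $i$ of $Y_h$ the weight $\log (B_h)_{ii}$, and extend additively to monomials. The exponents $n_a$ of a uniformly random monomial of degree $r_h$ in $M$ variables have mean $r_h/M$ and the Dirichlet-multinomial covariances
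$$\operatorname{Cov}(n_a,n_{a'})=\frac{r_h(r_h+M)}{M+1}\Big(\frac{\delta_{aa'}}M-\frac1{M^2}\Big).$$
By (4), the weight in block $h$ has variance at most
$$9R_h^2\,\frac{r_h(r_h+M)}{M+1}\le \frac{10S^2}{N^2}.$$
The blocks are independent, and the mean total weight $\bar w$ is at most $O(Nr)$. By Chebyshev's inequality, the proportion of monomials in $\mathcal P$ of weight greater than $\bar w+t$ is at most $10/(49f)<1/(4f)$.

**Step 2: a basis adapted to the determinants.** Let $\Pi_h$ be the diagonal monomial of $\Delta_h$. Consider the polynomials $\Delta_h^j\,\mathsf u$ of degree $r_h$, where $\mathsf u$ is a monomial not divisible by $\Pi_h$. They correspond bijectively to the monomials $\Pi_h^j\,\mathsf u$ of degree $r_h$.

Any monomial can be expanded in these polynomials by repeatedly replacing $\Pi_h$ with $\Delta_h$ minus the other $\ell_h!-1$ terms of the determinant. Each replacement lowers the degree of the remaining monomial factor in the diagonal variables, so the process has depth at most $r_h$. These polynomials therefore form a basis. The coordinates of a monomial in this basis are integers whose moduli sum to at most $(N!)^{r_h}$.

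The proportion of basis elements with $j\ge r_h/(2N^3)$ is
$$\binom{r_h-\ell_h\lceil r_h/(2N^3)\rceil+M-1}{M-1}\Big/\binom{r_h+M-1}{M-1}.$$
As $S\to\infty$, this tends to $(1-\ell_h/(2N^3))^{M-1}>1/2$.

Now take the product basis $\prod_h\Delta_h^{j_h}\mathsf u_h$ of $\mathcal P$. By Chebyshev's inequality, all but a proportion $4/m$ of its elements have $j_h\ge r_h/(2N^3)$ for at least $m/4$ values of $h$. So the proportion with $\sum_hj_h/r_h<\theta$ is at most $4/m\le1/(4f)$.

**Step 3: the auxiliary polynomial.** We seek $0\ne P\in\mathcal P$ with integer coefficients such that $Q(Y)=P(\Lambda^{-1}Y)$ satisfies:

- **(a)** $Q$ contains no monomial of weight greater than $\bar w+t$;
- **(b)** in the basis of Step 2, $Q$ involves only elements with $\sum_hj_h/r_h\ge\theta$.

These are at most $\dim\mathcal P/(2f)$ linear conditions on $P$. Replacing each $\Lambda_h^{-1}$ by the adjugate of $\Lambda_h$ only rescales $Q$. The conditions can therefore be written with coefficients that are algebraic integers of $E$, with all conjugates bounded by $e^{O(N^2r)}$.

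Expanding in an integral basis of $E$ gives at most $\frac12\dim\mathcal P$ equations with integer coefficients bounded by $e^{O(N^2r)}$. Siegel's lemma provides a nonzero integer solution with
$$\log\|P\|_1=O(N^2r).\tag{5}$$
Put $Q^*(W)=Q(BW)$. By (1), (5) and (a),
$$\|Q^*\|_1\le e^{t+O(N^2r)}.\tag{6}$$
By (b), and because the $B_h$ are diagonal, $Q^*$ has index at least $\theta$ at every point of $\mathcal D$.

**Step 4: transfer of the vanishing.** The polynomial
$$F(\Xi)=P(G\Xi)=Q^*(C\Xi)$$
has integer coefficients. We claim that it has index at least $1$ at every point of $\mathcal D$.

Put $\eta_h=e^{-\gamma S/r_h}\ge e^{-\gamma R_h}$ and $H=2N^32^N$. Let $C'_h$ be $C_h$ with the entries in positions $j\le k_h<i$ replaced by zero. Since $C_h'$ is block upper triangular, $C'\mathcal D\subset\mathcal D$.

Take $\Xi\in\mathcal D$ with entries bounded by $N$, and take complex matrices $\Theta_h$ with entries bounded by $\eta_h$. By Lemma 7,
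$$C(\Xi+\Theta)=C'\Xi+W,$$
where the entries of $C'\Xi$ are bounded by $H$ and those of $W_h$ are bounded by $H\eta_h$.

In the Taylor expansion $Q^*(C'\Xi+W)=\sum q_\alpha W^\alpha$, only terms with $\operatorname{ord}\alpha\ge\theta$ occur. Moreover,
$$\sum_\alpha|q_\alpha|H^{|\alpha|}\le(2H)^r\|Q^*\|_1,\qquad\prod_h\eta_h^{|\alpha_h|}=e^{-\gamma S\operatorname{ord}\alpha}.$$
With (6), this gives
$$|F(\Xi+\Theta)|\le\exp\big(t-\gamma\theta S+O(N^2r)\big).$$
For $\operatorname{ord}\alpha<1\le\theta/2$, Cauchy's estimate in $\Theta$ yields
$$|\partial_\alpha F(\Xi)|\le\exp\Big(S\Big[\frac{7\sqrt{fm}}N-\frac{\gamma m}{16N^3}+O\Big(\frac{N^2}{R_1}\Big)\Big]\Big)<1.\tag{7}$$
The last inequality holds for large $C_*$, because $\gamma m/N^3\ge\sqrt{C_*m}/N$ and $R_1\ge m\geq C_*N^4$.

Define a polynomial map $\Phi$ into $\mathcal D$ as follows. In each block, take the last column of the lower right corner to be a linear combination of the other $\ell_h-1$ columns of that corner. The coefficients of this combination and all other entries are independent variables. If $\ell_h=1$, the corner is zero.

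The map $\Phi$ has integer coefficients. Its image is Zariski dense in $\mathcal D$, since the determinant is irreducible. It sends the unit polydisc to matrices with entries bounded by $N$. By (7), for $\operatorname{ord}\alpha<1$ the integer polynomial $(\partial_\alpha F)\circ\Phi$ has supremum less than $1$ on the unit polydisc. All its coefficients therefore vanish, which proves the claim.

Let $g_{h,j}$ be the columns of $G_h$. For a matrix $Y_h$ with columns $y_1,\dots,y_N$, put
$$s_h(Y_h)=\det G_h\cdot\Delta_h(G_h^{-1}Y_h)=\det(g_{h,1},\dots,g_{h,k_h},y_{k_h+1},\dots,y_N).$$
The claim says that
$$P\text{ has index at least }1\text{ at every point of }\prod_h\{s_h=0\}.\tag{8}$$

**Step 5: specialization.** Fix $h$. Write the echelon basis of the span of $g_{h,1},\dots,g_{h,k_h}$ as
$$\mathbf e_p+\sum_{q\notin I}c_{pq}\mathbf e_q\qquad(p\in I).$$
Choose $p,q$ so that $c_h:=c_{pq}$ has height at least $\beta R_h$. Specialize the first $k_h$ columns of $Y_h$ to zero, the next $\ell_h-1$ columns to the vectors $\mathbf e_{q'}$ with $q'\notin I\cup\{q\}$, and the last column to $\mathbf e_p+z_h\mathbf e_q$. Every variable except one, $z_h$, is thereby assigned the value $0$ or $1$, and $s_h$ becomes a nonzero constant multiple of $z_h-c_h$.

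We make these substitutions one variable at a time, keeping a nonzero polynomial that satisfies (8) for the partially specialized $s_h$. To substitute $x=x_0$ in block $h$, write the current polynomial as $(x-x_0)^aP'$ with $P'|_{x=x_0}\ne0$.

The current $s_h$ is not divisible by $x-x_0$, since its final specialization is nonzero. Hence the points with $x\ne x_0$ are Zariski dense in the current product of hypersurfaces. At those points $P'$ has index at least $1$, so by closedness it has index at least $1$ on the whole product. Thus $P'|_{x=x_0}$ satisfies (8) after the substitution, and we continue with it.

We end with $0\ne P_0\in\mathbb Z[z_1,\dots,z_m]$ of degree at most $r_h$ in $z_h$ and of index at least $1$ at $(c_1,\dots,c_m)$. It is a Taylor coefficient of $P$ with respect to the specialized variables, so $\|P_0\|_1\le2^r\|P\|_1$. By (3) and (5), for large $C_*$,
$$m^{\kappa m}(r+\log\|P_0\|_1)\le O(N^2/m)\,\beta S\le\beta S\le r_h\operatorname{ht}(c_h).$$
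Also $r_h/r_{h+1}\ge m^\kappa$, since $S$ is large. This contradicts Lemma 6. ∎

## 3. Small points in a coset of $\mathcal O$

In this section, implied constants depend only on $K$.

Let $n\ge3$. Call $L\ge1$ *$n$-exceptional* if there are distinct $v_1,\dots,v_n\in K_{\mathbb R}$, all congruent modulo $\mathcal O$, and real numbers $a_{i\sigma}=a_{i\bar\sigma}$ such that, for all $i$ and $\sigma$,
$$|\sigma v_i|\le e^{a_{i\sigma}},\qquad\sum_{\sigma'} a_{i\sigma'}\le-L,\qquad|a_{i\sigma}|\le\frac{nL}{2D}.\tag{9}$$

**Proposition 8.** *The number of integers $j\ge0$ for which $2^j$ is $n$-exceptional is $O(n^8\log n)$.*

*Proof.* Let $L=2^j$ be $n$-exceptional. After discarding $O(\log n)$ values of $j$, we may assume that $L/n^4$ exceeds a large constant depending on $K$. We show that $R=nL$ is bad in the sense of Theorem 5, for suitable parameters.

**The norm.** Put $\mathbf 1=(1,\dots,1)$ and $V=K^n/K\mathbf 1$. Let $\Gamma$ be the image of $\mathcal O^n$ in $V$. The coordinates $z_i-z_n$ and a fixed integral basis of $K$ identify $\Gamma$ with $\mathbb Z^N$, where $N=D(n-1)$.

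For each $\sigma$ choose an index $i(\sigma)=i(\bar\sigma)$ minimizing $a_{i\sigma}$. Consider the linear forms
$$\sigma(z_i-z_{i(\sigma)}),\qquad i\ne i(\sigma),$$
with associated numbers $A=e^{a_{i\sigma}}$. Replace each pair of complex conjugate forms by twice the real part and twice the imaginary part of one of them. This gives $N$ independent real forms on $V_{\mathbb R}$. Their matrix is admissible for some $E$ and $c_0$ depending only on $K$. Let $\|\cdot\|$ be the resulting norm, with successive minima $\lambda_l$.

**A gap in the minima.** By (9), the numbers $A$ lie in $[e^{-R},e^R]$, and the sum of their logarithms is
$$\sum_{i,\sigma}a_{i\sigma}-\sum_\sigma a_{i(\sigma)\sigma}\le-nL/2.$$
So (1) and (2) give $\log\lambda_N\ge L/(2D)-O(n)$.

On the other hand, the class $y$ of $(v_1,\dots,v_n)$ is a nonzero element of $\Gamma$ with $\|y\|\le4$. Consider the consecutive ratios from the last minimum that is at most $4$ up to $\lambda_N$. We find $k<N$ with
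$$\lambda_{k+1}>4,\qquad g:=\log(\lambda_{k+1}/\lambda_k)\ge\frac{L}{4DN}.\tag{10}$$
Put $T=T_k$. Then $y\in T$.

Multiplication by an element of the integral basis has operator norm $O(1)$ for $\|\cdot\|$. As $g$ is large, it maps lattice vectors of norm at most $\lambda_k$ into $T$. Hence $T$ is a $K$-subspace.

**Covolumes.** Give $K_{\mathbb R}^n$ the Euclidean norm
$$|z|^2=\sum_{i,\sigma}e^{-2a_{i\sigma}}|\sigma z_i|^2,$$
and give $V_{\mathbb R}$ the quotient Euclidean norm. On $V_{\mathbb R}$ we have
$$\tfrac14\|z\|\le|z|\le\sqrt N\|z\|.$$
The first inequality uses the minimality of $a_{i(\sigma)\sigma}$. For the second, use the representative with $\sigma z_{i(\sigma)}=0$ for all $\sigma$.

For a rational subspace of $V$ or of $K^n$, let $\operatorname{cov}$ denote the covolume of its intersection with $\Gamma$ or $\mathcal O^n$, respectively. If $\widetilde{T'}\subset K^n$ is the preimage of $T'\subset V$, then
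$$\operatorname{cov}(\widetilde{T'})=\operatorname{cov}(T')\operatorname{cov}(K\mathbf 1).$$

Let $T'\ne T$ have rational dimension $k$. The minima of $T\cap\Gamma$ for $\|\cdot\|$ are $\lambda_1,\dots,\lambda_k$. Those of $T'\cap\Gamma$ are at least $\lambda_1,\dots,\lambda_{k-1},\lambda_{k+1}$, respectively. Minkowski's second theorem and the comparison of norms give
$$\operatorname{cov}(\widetilde{T'})\ge e^{g-O(n^2)}\operatorname{cov}(\widetilde T).\tag{11}$$

**The height of $T$ is large.** We use coordinatewise multiplication in $K^n$. This is a quantitative variant of an idea used to describe exceptional subspaces in [EF, §15]. Put $\tau=1+\operatorname{ht}(T)$.

Clearing denominators in the echelon basis gives a basis of $T$ consisting of integer vectors with entries bounded by $e^{O(n\tau)}$. Since $y\in T$ and the $v_i$ are distinct, none of the maps $z\mapsto z_i-z_{i'}$ with $i<i'$ vanishes on $T$. Their product is a nonzero polynomial of degree less than $n^2$ in the coefficients of this basis. It is therefore nonzero for some choice of coefficients in $\{0,\dots,n^2\}$.

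Lift the resulting vector to $\mathcal O^n$ with last coordinate zero, and add a suitable one of $0,\mathbf 1,\dots,n\mathbf 1$. We obtain $w\in\widetilde T\cap\mathcal O^n$ whose coordinates are distinct and nonzero, with $|\sigma w_i|\le e^{O(n\tau)}$.

The $K$-subspace $w^{-1}\widetilde T$ contains $\mathbf 1$, so it equals $\widetilde{T'}$ for some $T'\subset V$ of rational dimension $k$. We have $T'\neq T$. Otherwise $\widetilde T$ would contain $\mathbf 1,w,\dots,w^{n-1}$, which span $K^n$ by the Vandermonde determinant.

Put $q=\prod_{i,\sigma}\sigma w_i\in\mathbb Z\setminus\{0\}$. The vector $qw^{-1}$ lies in $\mathcal O^n$, and the conjugates of its coordinates are bounded by $e^{O(n^2\tau)}$. Multiplication by it embeds $\widetilde T\cap\mathcal O^n$ in $\widetilde{T'}\cap\mathcal O^n$ and has Euclidean operator norm at most $e^{O(n^2\tau)}$. Therefore
$$\operatorname{cov}(\widetilde{T'})\le e^{O(n^3\tau)}\operatorname{cov}(\widetilde T).$$
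Comparing with (10) and (11) gives $\tau\gg L/n^4$. Since $L/n^4$ is large,
$$\operatorname{ht}(T)\gg L/n^4=R/n^5.$$

**Conclusion.** The number $R=nL$ is bad with $N=D(n-1)$, $\gamma=1/(4D^2n^2)$ and $\beta=c\,n^{-5}$, where $0<c\le 1$ depends only on $K$. Distinct values of $j$ put $R$ in distinct dyadic intervals. Theorem 5 bounds their number by $O(n^8\log n)$. ∎

## 4. Proof of Theorem 3

Passing to a subgroup of finite index does not change the central embeddings, so we may assume $U\cong\mathbb Z^d$ with $d\ge10$. After scaling by an integer, we may assume $\mathfrak m\subset\mathcal O$. We may also assume $b\ge1$. Constants may now depend on $K$, $U$ and $b$, but not on the invariant measure $\mu$.

**Points with a vanishing coordinate.** Let $\sigma_0$ be non-central, and let $H=\ker\sigma_0\subset K_{\mathbb R}$. Since $H\cap K=0$, the map $\pi$ is injective on $H$. So $\mu|_{\pi(H)}$ pulls back to a finite $U$-invariant Borel measure on $H$.

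For any non-central $\sigma$, choose $u\in U$ with $|\sigma u|>1$. The sets
$$\{v\in H:|\sigma u|^l\le|\sigma v|<|\sigma u|^{l+1}\},\qquad l\in\mathbb Z,$$
are disjoint and have equal measure, so they are null. Hence
$$\mu\big(\pi(\ker\sigma_0)\setminus\pi(V_0)\big)=0.\tag{12}$$

**Dyadic decomposition.** Define the *depth* of $v$ by
$$\rho(v)=-\sum_{\sigma\text{ non-central}}\log|\sigma v|.$$
Units have norm $\pm1$, so $\rho$ is $U$-invariant. For $j\ge0$ put
$$Z_j=\pi\{v\in\Omega(b,1):2^j\le\rho(v)<2^{j+1}\},\qquad\delta_j=\sup_\mu\mu(Z_j).$$
For $\varepsilon<1/e$, (12) gives
$$\mu\big(\pi(\Omega(b,\varepsilon))\setminus\pi(V_0)\big)\le\sum_{j:\ 2^{j+1}>\log(1/\varepsilon)}\delta_j.$$
It therefore suffices to prove $\sum_j\delta_j<\infty$.

**Large mass gives an exceptional scale.** Write the elements of $U$ as $u^p$, with $p\in\mathbb Z^d$. Since the logarithmic embedding of $U$ is injective with discrete image, there are $c_1,c_2>0$ with
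$$c_1|p|_\infty\le\max_\sigma\big|\log|\sigma u^p|\big|\le c_2|p|_\infty.$$
Let $n\ge16D$, and let $j$ be large enough that $L=2^{j-1}\ge\max(1,D\log b)$. The box
$$\mathcal B=\{p\in\mathbb Z^d:|p|_\infty\le nL/(4Dc_2)\}$$
has $\gg(nL)^d$ elements.

By invariance of $\mu$, some $x\in X$ satisfies $u^px\in Z_j$ for at least $\mu(Z_j)|\mathcal B|$ values of $p\in\mathcal B$. For each such $p$, choose $w_p\in\Omega(b,1)$ with
$$\pi(w_p)=u^px,\qquad2L\le\rho(w_p)<4L,$$
and put $v_p=u^{-p}w_p$. All the $v_p$ lie over $x$, so they are congruent modulo $\mathcal O$.

For every non-central $\sigma$ we have $-4L<\log|\sigma w_p|<0$. If $v_p=v_{p'}$, then $w_p=u^{p-p'}w_{p'}$, and hence $|p-p'|_\infty\le4L/c_1$. Each value of $v_p$ is thus taken $O(L^d)$ times, and there are $\gg\mu(Z_j)n^d$ distinct values. Consequently there is a constant $C$ such that, if $\delta_j>Cn^{1-d}$, we can find $n$ distinct values $v_1,\dots,v_n$.

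Set $a_{i\sigma}=\log|\sigma v_i|$ for non-central $\sigma$, and $a_{i\sigma}=\log b$ for central $\sigma$. Then $|\sigma v_i|\le e^{a_{i\sigma}}$, and
$$\sum_\sigma a_{i\sigma}\le-2L+D\log b\le-L,\qquad|a_{i\sigma}|\le\frac{nL}{4D}+4L\le\frac{nL}{2D}.$$
So $L$ is $n$-exceptional.

**Summation.** By Proposition 8,
$$\#\{j:\delta_j>Cn^{1-d}\}\ll n^8\log n\qquad(n\ge16D).$$
Take $n=2^s$ and group the $\delta_j\le 1$ between consecutive thresholds. Since $d\ge10$,
$$\sum_j\delta_j\ll1+\sum_{s\ge1}s\,2^{8s}\,2^{(1-d)s}<\infty.\qquad∎$$

## 5. Proofs of Theorems 1 and 2 and Corollary 4

A point $\pi(v)$ with finite $U$-orbit satisfies $(u-1)v\in\mathfrak m$ for some $u\ne1$ in $U$, so $v\in K$. Also $K\cap V_0=0$. Thus
$$\text{finite orbits lie in }\pi(K),\qquad\text{and}\qquad\pi(K)\cap\pi(V_0)=\{0\}.\tag{13}$$
Write $\omega(b,\varepsilon)$ for the supremum in Theorem 3.

**Proof of Theorem 2.** Since some embedding is central, there is $0\ne v\in V_0$. The closure of $Uv$ is a compact invariant subset of $V_0\setminus\{0\}$. As $U$ is abelian, this set carries an invariant probability measure. Let $\nu$ be its image in $X$. Such measures are well known; see the discussion of partially hyperbolic actions in [LV].

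Fix $b>\max_\sigma|\sigma v|$. By Theorem 3, choose $\varepsilon$ with $\omega(b,\varepsilon)\le1/2$. The set
$$\mathcal W=\pi(\Omega(b,\varepsilon))\setminus\{0\}$$
is open, and $\nu(\mathcal W)=1$ because $\pi$ is injective on $V_0$.

By (13), every finitely supported invariant probability measure $\mu$ gives mass zero to $\mathcal W\cap\pi(V_0)$. Hence $\mu(\mathcal W)\le1/2$. Since $\mathcal W$ is open, this inequality passes to weak-∗ limits. So $\nu$ is not a limit of such measures.

For the second assertion, identify the Pontryagin dual of $\mathfrak m$ with $K_{\mathbb R}/\mathfrak m^*$, where $\mathfrak m^*$ is the dual lattice for the trace form. This lattice is also $U$-invariant. By the first assertion, $\widehat{\mathfrak m}$ carries an invariant probability measure $\nu$ that is not a limit of finitely supported ones.

Extend the Fourier transform $\widehat\nu:\mathfrak m\to\mathbb C$ by zero to $U\ltimes\mathfrak m$. The extension is a trace. If this amenable group were HS-stable, the Hadwin–Shulman criterion would express the trace as a pointwise limit of normalized traces of finite-dimensional unitary representations.

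The restriction of each such representation to $\mathfrak m$ is a sum of one-dimensional characters, with multiplicities invariant under $U$. Its normalized trace on $\mathfrak m$ is therefore the Fourier transform of a finitely supported $U$-invariant probability measure. These measures would converge to $\nu$, a contradiction. ∎

**Proof of Theorem 1.** Put
$$\xi=2\cos(2\pi/23),\qquad K_0=\mathbb Q(\xi),\qquad K=K_0\big(\sqrt{9-5\xi}\big).$$
The field $K_0$ is totally real of degree $11$. The two largest conjugates of $\xi$ are $1.92\ldots$ and $1.70\ldots$, so exactly one conjugate of $9-5\xi$ is negative. Hence $K$ has degree $22$, with $20$ real embeddings and one pair of non-real embeddings.

By Dirichlet's theorem, the unit groups of $K$ and $K_0$ have ranks $20$ and $10$. The image of the norm map between them contains all squares, so its kernel has rank $10$. Let $U\cong\mathbb Z^{10}$ be a subgroup of this kernel. For a non-real embedding $\sigma$ and $u\in U$,
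$$|\sigma u|^2=\sigma\big(\mathrm N_{K/K_0}u\big)=1.$$
Thus $\sigma$ is central. Theorem 2 applies to the action on $\widehat{\mathcal O}\cong\mathbb T^{22}$ and to the group $U\ltimes\mathcal O\cong\mathbb Z^{10}\ltimes\mathbb Z^{22}$. ∎

**Proof of Corollary 4.** Let $\mu_i\to\mu$, where $\mu_i$ is uniform on an orbit of size $n_i\to\infty$. Let $\mu_i'$ be the image of $\mu_i\times\mu_i$ under $(x,y)\mapsto x-y$, and define $\mu'$ likewise. These measures are invariant, and $\mu_i'\to\mu'$.

By (13), $\mu_i'(\pi(V_0))=\mu_i'(\{0\})=1/n_i$. Since $\pi(\Omega(b,\varepsilon))$ is open,
$$\mu'\big(\pi(\Omega(b,\varepsilon))\big)\le\omega(b,\varepsilon).$$
Letting $\varepsilon\to0$ and then $b\to\infty$ gives $\mu'(\pi(V_0))=0$. Finally, for every $x\in X$,
$$\mu(x+\pi(V_0))^2\le\mu'(\pi(V_0))=0.\qquad∎$$
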